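\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=2.5cm]{geometry}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{thrm}{Theorem}[section]
\newtheorem*{thrm*}{Theorem}
\newtheorem{lemma}[thrm]{Lemma}
\newtheorem{prop}[thrm]{Proposition}
\newtheorem{dfn}[thrm]{Definition}
\numberwithin{equation}{section}
\allowdisplaybreaks

\newcommand{\R}{\mathbb R}
\newcommand{\e}{\varepsilon}
\newcommand{\vf}{\varphi}
\newcommand{\p}{\partial}
\newcommand{\ud}{\,\textnormal d}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cI}{\mathcal I}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cP}{\mathcal P}
\newcommand{\cM}{\mathcal M}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\Id}{\textnormal{Id}}
\DeclareMathOperator{\dv}{div}

\begin{document}

\title[Aggregation-diffusion with attraction of finite range]{The asymptotic behavior of aggregation-diffusion equations with attraction of finite range}
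\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider the aggregation-diffusion equation with porous medium exponent $m>2$ and a radial attractive force that vanishes beyond a finite distance. In every dimension, and with no symmetry or smallness assumption, we prove that solutions have bounded second moment and converge to a single stationary state. The limit is a finite or countable sum of radial bumps lying out of each other's reach. The proof rests on a quantitative estimate of the mass surrounding a bump, and on a modification of the second moment which is insensitive to the pressure inside the bumps.
\end{abstract}

\maketitle

\section{Introduction}

This paper deals with the behavior for large times of the solutions to
\begin{equation}\label{eq:main}
\p_t\rho=\Delta\rho^m+\dv(\rho\,\nabla W*\rho)\qquad\text{in }(0,\infty)\times\R^d,
\end{equation}
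where $d\ge1$, $m>2$, and the attractive force $-\nabla W$ has finite range.

Let us first describe the setting. We assume that $W(x)=w(|x|)$, where $w$ is Lipschitz continuous, $w(0)=0$, and for some $L>0$ the following holds:
\begin{itemize}
\item[(W1)] $w'>0$ a.e.\ in $(0,L)$ and $w'=0$ in $(L,\infty)$;
\item[(W2)] for every $r>0$ there is $\Lambda>0$ such that $w''\le\Lambda w'$ in the sense of distributions in $(r,\infty)$.
\end{itemize}
Condition (W2) is satisfied, for instance, if $w'$ is positive and $C^1$ in $(0,L)$ and non-increasing near $L$. Equations of the form \eqref{eq:main} describe biological aggregation with an aversion to crowding~\cite{TBL}, and $L$ is the sensing radius of the individuals. Our assumptions cover the adhesion force $w'=\mathbf 1_{(0,L)}$ of~\cite{APS}, the bounded confidence force $w'=r\mathbf 1_{(0,L)}$ of opinion dynamics~\cite{BHT}, and the usual smooth compactly supported kernels.

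Introducing the pressure, the force and the velocity
\[
p=\tfrac m{m-1}\rho^{m-1},\qquad F=-\nabla W*\rho,\qquad v=F-\nabla p,
\]
the equation becomes $\p_t\rho+\dv(\rho v)=0$, so the mass $M$ is preserved. Moreover, \eqref{eq:main} is the Wasserstein gradient flow of
\[
\cE(\rho)=\frac1{m-1}\int\rho^m+\frac12\int\rho\,W*\rho\ \ge0,
\qquad\text{with dissipation}\qquad \cD(\rho)=\int\rho|v|^2 .
\]
Given $0\le\rho_0\in L^1\cap L^\infty$ with finite second moment, by a \textit{solution} we mean a non-negative distributional solution $\rho\in C([0,\infty);L^1)\cap L^\infty((0,\infty)\times\R^d)$ with $\rho(0)=\rho_0$, $\rho^m\in L^2_{loc}([0,\infty);H^1)$ and
\begin{equation}\label{eq:diss}
\int_0^\infty\cD(\rho(t))\ud t\le\cE(\rho_0).
\end{equation}
This is the usual class, and solutions are constructed by approximation, see~\cite{AGS,BRB,KZ}. We will not need their uniqueness. A \textit{stationary state} is a bounded, uniformly continuous and integrable $u\ge0$ with $\nabla u^m+u\nabla W*u=0$. A \textit{bump} of radius $R\in(0,\infty)$ is a radial stationary state which vanishes for $|x|\ge R$ and is strictly decreasing in $|x|$ on $[0,R]$.

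Much is known about \eqref{eq:main} when $w'>0$ on the whole half-line, see the survey~\cite{CCY}. In this case stationary states are radially decreasing~\cite{CHVY}, and for $m\ge2$ they are determined by their mass up to translations~\cite{DYY}. For the dynamics, the main obstacle is that mass might escape to infinity. It was overcome in~\cite{CHVY} for the planar Newtonian potential, and in~\cite{Shu} for symmetric solutions on the line, under a polynomial lower bound for $w'$ at infinity. Quantitative convergence and stability estimates around a single profile have been obtained recently in~\cite{Deng1,Deng2}. For the formation of clumps and their metastability we refer to~\cite{BFH,CCY}.

If the range is finite the picture changes. No force acts at large distances, and every sum of translated bumps whose supports are at distance at least $L$ is stationary. Thus the equilibria form an infinite-dimensional continuum, since both the positions and the masses of the bumps can be varied. The radial symmetry of the components of a stationary state was proved in~\cite{AB}, where patterns with many bumps are also observed numerically. In the absence of diffusion, convergence to separated clusters follows from the monotonicity of all convex moments~\cite{CFT}, a property that diffusion destroys. To the best of our knowledge, neither convergence nor tightness was known for \eqref{eq:main} with a force of finite range and general data, even for $d=1$. We prove both.

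\begin{thrm*}
Let $d\ge1$, $m>2$, and let $W$ satisfy \textnormal{(W1)} and \textnormal{(W2)}. Every solution $\rho$ of \eqref{eq:main} with mass $M>0$ satisfies
\[
\sup_{t\ge0}\int|x|^2\rho(t,x)\ud x<\infty .
\]
Moreover, there is a finite or countable family of bumps $b_j$, of radii $R_j$, and of points $y_j\in\R^d$ such that
\begin{itemize}
\item[(i)] $|y_i-y_j|\ge R_i+R_j+L$ for $i\ne j$, and $\sum_j\int b_j=M$;
\item[(ii)] $\rho(t)\to\sum_jb_j(\cdot-y_j)$ in $L^1(\R^d)\cap L^\infty(\R^d)$ as $t\to\infty$.
\end{itemize}
\end{thrm*}

Note that the whole trajectory converges and that no translations are needed. The family can be infinite, as one sees by taking a stationary initial datum. The assumption $m>2$ makes attraction prevail at low densities. For $m\le2$ diffusion can prevail instead, and mass may spread~\cite{BDF,CCY}.

The first ingredient of the proof is the following estimate, which bounds the mass around a bump linearly by the dissipation. Together with \eqref{eq:diss}, it shows that the mass of each bump has finite total variation in time.

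\begin{thrm}\label{thm:shell}
Let $b$ be a bump of radius $R$ and let $K>0$. There exist $0<h<\min\{R,L/120\}$, $\eta_0>0$ and $C>0$ with the following property. If $0\le u\le K$ is continuous and integrable, $u^m\in W^{1,1}_{loc}$, and for some $z\in\R^d$
\[
\sup_{|x|\le R+L-h}|u(z+x)-b(x)|\le\eta_0,
\]
then
\[
\int_{\{R+2h<|x-z|<R+4h\}}u\ud x\le C\,\cD(u).
\]
\end{thrm}

Let us explain why this is not enough. The constants in Theorem~\ref{thm:shell} degenerate for light bumps, and light clusters evolve slowly. They can therefore merge or split at arbitrarily late times, at almost no cost in energy, and their pressure could in principle carry mass to infinity or displace the heavier bumps. To rule this out we replace $|x|^2/2$ in the second moment by a convex function which is affine on each cluster. This function is selected at every time by a maximization problem, so its variation produces no error. Convexity gives the attraction a favorable sign, and only the pressure outside the clusters remains. We show that, up to integrable terms, this pressure is dominated by the attraction.

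The argument gives no rate of convergence, and it does not determine the number or the masses of the limiting bumps from the initial datum.

\section{Stationary States and the Estimate Around a Bump}

In this section we classify the stationary states and prove Theorem~\ref{thm:shell}. We write $u(A)=\int_Au$ and set
\[
r_0=L/10,\qquad \theta_0=\frac{d+1}{d(m-1)+1}.
\]
Since $m>2$, we have $\frac1{m-1}<\theta_0<1$. By (W1) and (W2), $w'$ is bounded away from zero on compact subsets of $(0,L)$. We begin with an estimate along rays.

\begin{lemma}\label{lem:ray}
Let $R,h,\kappa>0$, $z\in\R^d$, and
\[
S=\{R<|x-z|<R+3h\},\qquad S'=\{R+h<|x-z|<R+3h\}.
\]
Let $u\ge0$ be continuous with $u^m\in W^{1,1}(S)$. Assume that the radial derivative about $z$ satisfies $\p_ru^m\le-\kappa u+uf$ a.e.\ in $S$, where $f\ge0$. Then, with $C=C(d,R,h)$,
\[
u(S')\le\frac C{\kappa^2}\int_Suf^2+\frac C\kappa\int_{S\cap\{u^{m-1}\ge\kappa h/16\}}u^m .
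\]
\end{lemma}

\begin{proof}
By polar coordinates it suffices to argue on almost every ray. Set $y(r)=\int_r^{R+3h}u$ and $G=\int_R^{R+3h}uf^2$. Integrating the assumption and using $f\le\frac\kappa2+\frac{f^2}{2\kappa}$, we get
\[
u^m(r)\ge\frac\kappa2y(r)-\frac G{2\kappa}.
\]
If $y(R+h)\le2G/\kappa^2$ we are done. Otherwise $u^m\ge\kappa y/4$ on $(R,R+h)$. There $-y'\ge(\kappa y/4)^{1/m}$, and so $y(r)^{1-1/m}\ge\frac12(\kappa/4)^{1/m}(R+h-r)$. Hence on $(R,R+h/2)$ we have both $u^{m-1}\ge\kappa h/16$ and $u^m\ge\kappa y(R+h)/4$. This bounds $y(R+h)$ by the last term.
\end{proof}

The symmetry in the next proposition is the one found in~\cite{AB}. We include a proof under our assumptions, which is an infinitesimal version of the continuous Steiner symmetrization used in~\cite{CHVY}. The uniqueness relies on the interpolation curve of~\cite{DYY}.

\begin{prop}\label{prop:stat}
Every stationary state $u$ is the sum of at most countably many translated bumps, whose supports are at mutual distance at least $L$. Two bumps with the same mass coincide. If $\int u\le M$, then
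\begin{equation}\label{eq:statbound}
u(x)\le C\,u(B_{r_0}(x))^{\theta_0}\qquad\text{for all }x\in\R^d,
\end{equation}
with $C=C(d,m,W,M)$.
\end{prop}

\begin{proof}
Note that $u$ tends to zero at infinity and is $C^1$ in $\{u>0\}$. The function $\frac m{m-1}u^{m-1}+W*u$ is constant on each component of this set.

\noindent\textbf{Step 1:} Fix a direction, say $e_1$, and write $x=(x_1,x')$. We call \textit{chord} a component $I$ of the intersection of a set $\{u>s\}$, $s>0$, with a line parallel to $e_1$. Let $I^-,I^+$ be its left and right endpoints, and $c_I$ the first coordinate of its midpoint. Let $\nu$ be the measure on chords given by $\textnormal ds\ud x'$ times the counting measure, so that $\int uf=\int(\int_If)\ud\nu(I)$. Set
\[
g_I(x)=\int_I\p_1W(x-y)\ud y_1=W(x-I^-)-W(x-I^+).
\]
By (W1),
\begin{equation}\label{eq:sign}
\begin{gathered}
g_I\text{ is odd with respect to }\{x_1=c_I\}\text{ and non-negative in }\{x_1>c_I\},\\
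\text{where it is positive exactly when }|x-I^+|<L.
\end{gathered}
\end{equation}
Suppose that $c_I>c_J$. After cancellation, $\int_Ig_J$ is the integral of $g_J$ over the segment on which $x_1-c_J$ runs from $|I_1^--c_J|$ to $I_1^+-c_J$. Hence $\int_Ig_J\ge0$, with strict inequality if an endpoint of $I$ is at distance less than $L$ from an endpoint of $J$.

On the other hand $\int_Ig_J=-\int_Jg_I$. Since $u$, and thus $W*u$, takes the same value at $I^\pm$, we also have $\int(\int_Ig_J)\ud\nu(J)=\int_I\p_1(W*u)=0$. Therefore
\[
\iint(\arctan c_I-\arctan c_J)\Big(\int_Ig_J\Big)\ud\nu(I)\ud\nu(J)=0 .
\]
The integrand is non-negative. So $c_I=c_J$ for almost every pair of chords having two endpoints at distance less than $L$.

\noindent\textbf{Step 2:} Each point $x$ of the open set $G=\{u>0,\ \p_1u\ne0\}$ is an endpoint of exactly one chord $I(x)$. By the one-dimensional area formula, almost every chord has both endpoints in $G$, and a set of chords is $\nu$-null if and only if the set of their endpoints in $G$ is Lebesgue null. By Step 1 there is then a function $c$ on $\overline G$ such that $c(x)=c_{I(x)}$ a.e.\ in $G$, and $c(x)=c(y)$ whenever $|x-y|<L$.

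Let $x\in\overline G$ with $u(x)>0$. Only the chords with an endpoint in $B_L(x)$ contribute to $\p_1(W*u)(x)=\int g_I(x)\ud\nu(I)$. They have positive measure, and almost all of them satisfy $c_I=c(x)$. By \eqref{eq:sign},
\begin{equation}\label{eq:strict}
\operatorname{sign}\p_1u(x)=-\operatorname{sign}(x_1-c(x)).
\end{equation}

Let $U$ be a component of $\{u>0\}$, let $c_0$ be a value of $c$ on the non-empty set $U\cap G$, and set
\[
U^\pm=\{x\in U\cap\overline G:\ c(x)=c_0,\ \pm(x_1-c_0)>0\}.
\]
By \eqref{eq:strict} these sets lie in $G$, they are not both empty, and they are open and relatively closed in $U\cap\{\pm(x_1-c_0)>0\}$. Let $x^*$ be the reflection of $x$ across $\{x_1=c_0\}$. For a.e.\ $x\in U^\pm$, the point $x^*$ is the other endpoint of $I(x)$. By continuity, for every $x\in U^\pm$ we have $u(x^*)=u(x)$, $[x,x^*]\subset U$ and $x^*\in U^\mp$.

It follows that the relative closure of $U^+\cup U^-$ in $U$ is open. Indeed, around one of its points on the hyperplane, one half of a small ball meets $U^+$ or $U^-$ and so is contained in it, and the other half is its reflection. Hence this closure is $U$. Thus $u|_U$ is symmetric with respect to $\{x_1=c_0\}$ and strictly decreasing in $|x_1-c_0|$.

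The direction was arbitrary, and all these hyperplanes pass through a maximum point of $u|_U$. So $u|_U$ is radial and strictly decreasing, and $U$ is a ball of radius $R\le\infty$. Two components at distance less than $L$ would have the same $c_0$ in every direction, hence the same center, which is impossible. In particular, the restriction $b$ of $u$ to each component is itself stationary.

\noindent\textbf{Step 3:} Let $b$ be centered at the origin. We show that $R<\infty$ and prove \eqref{eq:statbound}. Write $V_t(|x|)=W*\mathbf 1_{B_t}(x)$. By \eqref{eq:sign}, $V_t$ is non-decreasing, and $V_t'(\varrho)>0$ if $\varrho>0$ and $|\varrho-t|<L$. By the layer cake formula,
\begin{equation}\label{eq:inward}
\p_r(W*b)\ge0\ \text{ in }\R^d,\qquad \p_r(W*b)>0\ \text{ for }0<|x|<R+L .
\end{equation}
Let $r=r_0/4$. The increments of $V_t$ over $[t-r/2,t]$ and over $[t,t+r/2]$ are positive and continuous in $t\ge r$. As $t\to\infty$ they tend to the corresponding positive increments for a half-space. Thus they are at least some $c>0$.

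Assume that $R\ge2r$ and let $r\le\varrho\le R-r$. The level sets $\{b>s\}$ with $s<b(\varrho)$ are balls with radii in $(\varrho,R)$, so
\[
\tfrac m{m-1}b(\varrho)^{m-1}=W*b(R)-W*b(\varrho)\ge c\,b(\varrho).
\]
As $m>2$, we obtain $b\ge c'>0$ in $B_{R-r}$. Hence $R<\infty$, and $b(B_{r_0}(x))\ge c''>0$ for every $x\in B_R$. Since $b^{m-1}\le M\sup W$, this gives \eqref{eq:statbound}.

If instead $R<2r$, then $b(B_{r_0}(x))$ equals the mass $M_b$ of $b$ for every $x\in B_R$. The function $b^{m-1}$ is Lipschitz with constant $CM_b$, so $b\ge b(0)/2$ in a ball of radius $c\,b(0)^{m-1}/M_b$. Hence $b(0)^{1+d(m-1)}\le CM_b^{d+1}$, which is \eqref{eq:statbound}.

\noindent\textbf{Step 4:} Let $b_0\ne b_1$ be bumps with the same mass. In~\cite[Section 2]{DYY} any two distinct continuous, compactly supported and strictly radially decreasing densities of equal mass are joined by a curve $(b_t)_{t\in[0,1]}$ of uniformly bounded, radially non-increasing densities with the following properties:
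\begin{itemize}
\item the curve is Lipschitz for the Wasserstein distance $d_2$;
\item $t\mapsto\int b_t^m$ is strictly convex if $m>2$;
\item $t\mapsto\int b_t\,\widetilde W*b_t$ is convex for every smooth radial $\widetilde W$ whose radial derivative is positive and bounded.
\end{itemize}
These are Propositions 2.2--2.4 of~\cite{DYY} and the multidimensional version of the last one proved there. By monotonicity in $|x|$, the curve is also continuous in $L^1$. Approximating $W$ uniformly, we see that $t\mapsto\cE(b_t)$ is continuous and strictly convex on $[0,1]$.

By \eqref{eq:inward}, the function $\frac m{m-1}b_0^{m-1}+W*b_0$ attains its minimum at every point of the support of $b_0$. The convexity of $s\mapsto s^m$ then gives
\[
\cE(b_t)-\cE(b_0)\ge\frac12\int(b_t-b_0)\,W*(b_t-b_0)\ge-C\|b_t-b_0\|_{L^1}\,d_2(b_t,b_0)=-o(t).
\]
The same holds at $t=1$, and this contradicts strict convexity.
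\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:shell}]
We may take $z=0$. By \eqref{eq:inward} there is $\kappa>0$ such that $\p_r(W*b)\ge3\kappa$ for $R\le|x|\le R+L/2$. Choose $h$ so small that $K\int_{\{|y|\ge L-5h\}}|\nabla W|\le\kappa$. Then the part of $u$ outside $B_{R+L-h}$ exerts a force of size at most $\kappa$ on $S=\{R+h<|x|<R+4h\}$. For $\eta_0$ small we deduce that
\[
\p_r(W*u)\ge\kappa\qquad\text{and}\qquad u^{m-1}<\kappa h/16\qquad\text{in }S.
\]
Since $\nabla u^m=-u\nabla W*u-uv$, Lemma~\ref{lem:ray} applies with $f=|v|$, and its last term vanishes.
\end{proof}

\section{Persistence of the Bumps}

From now on $\rho$ is a fixed solution, $K=\|\rho\|_{L^\infty}$ and $\cD(t)=\cD(\rho(t))$. A bounded weak solution of $\p_t\rho=\Delta\rho^m-\dv(\rho F)$ with $F$ bounded is uniformly continuous on $[1,\infty)\times\R^d$, see~\cite{DiB,KZ}. Moreover, for every $\vf\in C^2$ with bounded Hessian, $t\mapsto\int\vf\rho$ is $C^1$ and
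\begin{equation}\label{eq:weak}
\frac{\textnormal d}{\textnormal dt}\int\vf\rho=\int\rho^m\Delta\vf-\frac12\iint\big(\nabla\vf(x)-\nabla\vf(y)\big)\cdot\nabla W(x-y)\,\rho(x)\rho(y).
\end{equation}

Let $t_k\to\infty$ and $x_k\in\R^d$. Along a subsequence, $\rho(t_k+\cdot,x_k+\cdot)$ converges locally uniformly, and so do the forces, because $\nabla W$ has compact support. By \eqref{eq:diss}, the fluxes $\rho v$ tend to zero in $L^1$ on bounded time intervals. Hence the limit is a stationary state of mass at most $M$. We call it a \textit{limit state} along $(t_k,x_k)$.

\begin{dfn}
A \textnormal{track} is a pair $(b,z)$, where $b$ is a bump of radius $R$ and $z$ is a Lipschitz curve defined for large times, such that $\rho(t,z(t)+\cdot)\to b$ locally uniformly in $B_{R+L}$ as $t\to\infty$. Its mass is $\int b$.
\end{dfn}

If $(b,z)$ and $(b',z')$ are tracks, then by Proposition~\ref{prop:stat} every limit point of $|z(t)-z'(t)|$ is either $0$ or at least $R+R'+L$. By continuity, one of two things happens. Either $z-z'\to0$ and $b=b'$, in which case we identify the two tracks, or $\liminf|z-z'|\ge R+R'+L$. The masses of distinct tracks therefore add up to at most $M$.

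\begin{prop}\label{prop:track}
Suppose that a limit state along $(t_k,x_k)$ contains the bump $b$, centered at the origin. Then there is a track $(b,z)$ such that $z(t_k)-x_k\to0$ along a subsequence.
\end{prop}

\begin{proof}
Let $R,h,\eta_0$ be as in Theorem~\ref{thm:shell}, and decrease $\eta_0$ so that $b>\eta_0$ in $B_{R-h}$. Fix a smooth radial cutoff $\zeta$, equal to $1$ in $B_{R+2h}$ and supported in $B_{R+3h}$. Set
\[
\eta(t,z)=\sup_{|x|\le R+L-h}|\rho(t,z+x)-b(x)|,\qquad G(t,z)=\int(x-z)\zeta(x-z)\rho(t,x)\ud x .
\]

\noindent\textbf{Step 1:} The function $G$ is $C^1$ and $\p_tG$ is bounded. Where $\eta\le\eta_0$ we have $D_zG=-(\int b)\Id+O(\eta_0)$, which is uniformly invertible if $\eta_0$ is small. Since $\eta(t_k,x_k)\to0$, for large $k$ the map $G(t_k,\cdot)$ has a zero $z_k(t_k)=x_k+o(1)$. By the implicit function theorem, this zero continues as a curve $z_k(t)$, with speed bounded independently of $k$, for as long as $\eta(t,z_k(t))\le\eta_0/2$. During this time, by Theorem~\ref{thm:shell}, the mass $M_k(t)=\int\zeta(x-z_k(t))\rho$ satisfies
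\begin{equation}\label{eq:massvar}
|M_k'|\le C\int_{\{R+2h<|x-z_k|<R+4h\}}\rho\,(|v|+1)\le C\,\cD(t).
\end{equation}

Let $u$ be a limit state obtained along times and points at which $\eta\le\eta_0$ and $G=0$. By Theorem~\ref{thm:shell} it vanishes for $R+2h<|x|<R+4h$, and it is positive in $B_{R-h}$. By Proposition~\ref{prop:stat}, exactly one of its bumps meets $B_{R+2h}$. This bump is contained in that ball, has mass $\int\zeta u$, and is centered at the origin because $\int x\zeta u=0$.

Fix $0<\eta_1<\eta_0/2$, and suppose that for infinitely many $k$ there is a first time $s_k\ge t_k$ with $\eta(s_k,z_k(s_k))=\eta_1$. By \eqref{eq:massvar} and \eqref{eq:diss}, $M_k(s_k)\to\int b$. By uniqueness, the central bump of a limit state along $(s_k,z_k(s_k))$ is $b$. This limit state then equals $b$ in $B_{R+L}$, contradicting $\eta_1>0$. Thus $z_k$ is defined on $[t_k,\infty)$ for large $k$, and
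\begin{equation}\label{eq:stable}
\sup_{t\ge t_k}\eta(t,z_k(t))\to0\qquad\text{as }k\to\infty.
\end{equation}

\noindent\textbf{Step 2:} For fixed large $k$, $M_k(t)$ converges as $t\to\infty$ by \eqref{eq:massvar}. All limit states along the curve $z_k$ therefore have the same central bump $b_k$, so $(b_k,z_k)$ is a track. Moreover $\int b_k\to\int b$.

There are only finitely many tracks of mass larger than $\frac12\int b$. So, along a subsequence, all the $(b_k,z_k)$ are identified with a single track, which has mass $\int b$ and is thus of the form $(b,z)$. By \eqref{eq:stable} and Proposition~\ref{prop:stat}, for any choice of $s_k\ge t_k$ the limit points of $|z_k(s_k)-z(s_k)|$ are $0$ or at least $L$. Hence, for large $k$, the function $|z_k-z|$ never takes the value $L/2$ on $[t_k,\infty)$. Since it tends to zero at infinity, it stays below $L/2$. We conclude that $z_k(t_k)-z(t_k)\to0$.
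\end{proof}

\section{The Pressure of Light Clusters}

Here we show that, in an integral sense, the pressure is bounded by a superlinear power of the local mass. Choose $\theta\in(\frac1{m-1},\theta_0)$ so close to $\frac1{m-1}$ that
\[
\beta:=(m-1)\theta-1\ \le\ \frac\gamma4,\qquad\text{where}\quad\gamma:=\frac{1-\theta}d ,
\]
and fix an integer $n$ with $(n-1)\beta\ge12$. Let $0\le\chi\le1$ be a smooth radial function, equal to $1$ in $B_{r_0}$ and supported in $B_{2r_0}$, such that $|\nabla\chi|+|D^2\chi|\le C\chi^{1-\beta/2}$. A high power of a standard cutoff will do. We define the \textit{local mass} and the \textit{distant attraction} by
\[
\mu=\chi*\rho,\qquad \iota(x)=\int_{\{|x-y|\ge r_0\}}|\nabla W(x-y)|\rho(y)\ud y .
\]
We write $\lesssim$ for inequalities up to a constant depending only on $d,m,W,M,K$ and $\cE(\rho_0)$. Then $\iota\lesssim1$ and, using H\"older's inequality for the last bound,
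\begin{equation}\label{eq:mu}
|F(x)|+\rho(B_{4r_0}(x))\lesssim\mu(x)+\iota(x),\qquad|\nabla\mu|\lesssim\chi^{1-\beta/2}*\rho\lesssim\mu^{1-\beta/2}.
\end{equation}
By \eqref{eq:statbound} we can fix $A\ge1$ such that $u\le\frac A4(\chi*u)^\theta$ for all stationary states of mass at most $M$. Set
\[
\cP(t)=\int_{\{\rho>2A\mu^\theta\}}\rho^m\ud x,\qquad\cI_\e(t)=\int_{\{\mu\le\e\}}\rho\,\iota\ud x .
\]
Outside the set defining $\cP$ we have
\begin{equation}\label{eq:lowp}
\rho^{m-1}\lesssim\mu^{1+\beta}.
\end{equation}

\begin{prop}\label{prop:pressure}
For all $\e,\lambda>0$ there exists $T$ such that
\[
\int_{t_0}^{t_1}\cP\ud t\le\lambda\Big(1+\int_{t_0}^{t_1}\cI_\e\ud t\Big)\qquad\text{whenever }T\le t_0\le t_1 .
\]
\end{prop}

\begin{proof}
In this proof the constants may depend on $\e$. Let $0<\mu_1<\e$ be small. Passing to limit states, we find $T\ge1$ such that $\rho\le\frac A2(\chi*\rho)^\theta$ wherever $t\ge T$ and $\chi*\rho\ge\mu_1$.

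To avoid degeneracies we fix $0<\tau<\mu_1$ and, within this proof, we let $\mu=\tau+\chi*\rho$, also in the definition of $\cP$. The set defining $\cI_\e$ is left unchanged. The bounds \eqref{eq:mu} and \eqref{eq:lowp} remain true, and no constant will depend on $\tau$ or $\mu_1$. Set
\[
\sigma=A\mu^\theta,\qquad s=\rho/\sigma,\qquad\xi=(1-1/s)_+ .
\]
For $t\ge T$, on $\{s>1/2\}$ we have
\begin{equation}\label{eq:onset}
\chi*\rho<\mu_1,\qquad\mu\le2\mu_1,\qquad\mu^{1+\beta}\lesssim\rho^{m-1},\qquad s\lesssim\mu^{-1}.
\end{equation}

\noindent\textbf{Step 1:} We first prove a pointwise inequality. Let $s(x)>1/2$ and let $B$ be the ball centered at $x$ with radius $C_1\mu(x)^\gamma$. By \eqref{eq:mu}, $\mu^{\beta/2}$ is Lipschitz. Since $\beta/2<\gamma$, for $\mu_1$ small we have $\frac12\mu(x)\le\mu\le2\mu(x)$ in $B$, and $B\subset B_{r_0}(x)$. By Chebyshev's inequality, $|B\cap\{s>1/2\}|\le4\mu(x)^{1-\theta}\le|B|/2$ for a suitable $C_1=C_1(d)$. Hence, by~\cite[Lemma 7.16]{GT}, every continuous $f\in W^{1,1}_{loc}$ vanishing on $\{s\le1/2\}$ satisfies
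\begin{equation}\label{eq:hardy}
|f(x)|\lesssim\int_B\frac{|\nabla f(y)|}{|x-y|^{d-1}}\ud y\lesssim\mu(x)^\gamma\,\cM(\mathbf 1_B|\nabla f|)(x),
\end{equation}
where $\cM$ is the Hardy--Littlewood maximal operator.

Let us apply this to $f=\min\{(2s-1)_+,1\}$. On $\{1/2<s<1\}$ the pressure is comparable to $\mu^{1+\beta}$ and $\nabla p=F-v$. So by \eqref{eq:mu},
\[
|\nabla f|\lesssim\big(\mu^{-1-\beta}(|v|+\iota)+\mu^{-\beta}\big)\mathbf 1_{\{s>1/2\}}.
\]
If $s(x)>1$ then $f(x)=1$, while the term $\mu^{-\beta}$ contributes to \eqref{eq:hardy} only the small quantity $C\mu(x)^{\gamma-\beta}$. It follows that $\mu^3\lesssim\cM\big(\mu^{2-\beta}(|v|+\iota)\mathbf 1_{\{s>1/2\}}\big)$ on $\{s>1\}$. Since $\cM$ is bounded on $L^2$ and $\mu^{4-2\beta}\lesssim\rho$ on $\{s>1/2\}$, we obtain for a.e.\ $t\ge T$
\begin{equation}\label{eq:rem}
\int_{\{s>1\}}\mu^6\ud x\lesssim\cD+\cI_\e .
\end{equation}

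\noindent\textbf{Step 2:} Define $g$ by $g=0$ on $[0,1]$ and $g''(s)=\xi^ns^{-1-\beta}$. Then $g'\lesssim\xi^{n+1}$ and $g\le sg'$. Consider the entropy
\[
N(t)=\int H(\rho,\mu)\ud x,\qquad H(\rho,\mu)=\mu^\beta\sigma\,g(\rho/\sigma).
\]
We have $0\le N\lesssim1$, $H_\rho=\mu^\beta g'(s)$, and
\begin{equation}\label{eq:H}
0\le\rho H_\rho-H\lesssim\mu^\beta\rho\,\xi^{n+1},\qquad|H_\mu|\lesssim\mu^{\beta-1}\rho\,\xi^{n+1}.
\end{equation}
On bounded time intervals $H(\rho,\mu)$ is supported in a compact subset of $\{\rho>0\}$, where the equation is non-degenerate. The chain rule is thus justified by mollification, and
\begin{equation}\label{eq:N}
N'=-\int\nabla H_\rho\cdot\nabla\rho^m+\int\rho\,\nabla H_\rho\cdot F+\int H_\mu\,\p_t\mu .
\end{equation}
We estimate these three terms by means of
\[
\Gamma=\mu^\beta\sigma^ms^{m-1}g''(s)|\nabla s|^2\qquad\text{and}\qquad E=\mu^{-\beta}\rho^m\xi^n.
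\]
Note that $\mu\rho\,\xi^n\lesssim E$ and $\int\rho\,\iota\,\xi^n\le\cI_\e$ by \eqref{eq:onset}.

For the first term set $\omega=\nabla\mu/\mu$, so that $|\omega|\lesssim\mu^{-\beta/2}$ and
\[
\nabla H_\rho=\mu^\beta(g''\nabla s+\beta g'\omega),\qquad\nabla\rho^m=m\sigma^ms^{m-1}(\nabla s+\theta s\,\omega).
\]
Since $s^2g''+(g')^2/g''\lesssim\xi^ns^{1+\beta}$ for $s>1$, Young's inequality gives
\[
\nabla H_\rho\cdot\nabla\rho^m\ge\Gamma-C\rho^ms^\beta\xi^n\ge\Gamma-CE .
\]

For the second term, split $\nabla W=\vartheta\nabla W+(1-\vartheta)\nabla W$, where $\vartheta$ is a radial cutoff equal to $1$ in $B_{r_0/2}$ and supported in $B_{r_0}$. Let $F=F_1+F_2$ be the corresponding splitting of the force. Since $|F_1|\lesssim\mu$, Young's inequality and \eqref{eq:onset} yield
\[
|\rho\,\nabla H_\rho\cdot F_1|\le\tfrac12\Gamma+C\mu^{2+\beta}\rho^{2-m}\xi^n+C\mu\rho\,\xi^n\le\tfrac12\Gamma+CE .
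\]
By (W2), $\dv((1-\vartheta)\nabla W)$ is a measure bounded above by $C|\nabla W|$, so $-\dv F_2\lesssim\mu+\iota$. Using the identity $\rho\nabla H_\rho=\nabla(\rho H_\rho-H)+H_\mu\nabla\mu$ and \eqref{eq:H}, we get
\[
\int\rho\,\nabla H_\rho\cdot F_2=-\int(\rho H_\rho-H)\dv F_2+\int H_\mu\nabla\mu\cdot F_2\lesssim\int\rho(\mu+\iota)\xi^n\lesssim\int E+\cI_\e .
\]

For the third term, the equation gives $|\p_t\mu|\lesssim\chi^{1-\beta/2}*(\rho^m+\rho|F|)$. By \eqref{eq:lowp}, and since $\iota\lesssim\mu$ where $\chi*\rho>\e$,
\[
\rho^m+\rho|F|\lesssim\rho\mu+q,\qquad q:=\rho^m\mathbf 1_{\{s>2\}}+\rho\,\iota\,\mathbf 1_{\{\chi*\rho\le\e\}} .
\]
By \eqref{eq:mu}, $\mu(y)\lesssim\mu(x)+\iota(x)$ for $|x-y|\le2r_0$, and so $\chi^{1-\beta/2}*(\rho\mu)\lesssim\mu^{1-\beta/2}(\mu+\iota)$. By \eqref{eq:H}, this part contributes at most $C\int E+C\cI_\e$. Next, covering $B_{2r_0}(y)$ with balls of radius $r_0/2$ shows that $\int_{B_{2r_0}(y)}\rho/\mu\lesssim1$ for every $y$. By Fubini's theorem, $q$ then contributes at most $C\int q=C(\cP+\cI_\e)$.

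Inserting these bounds in \eqref{eq:N}, we arrive at
\begin{equation}\label{eq:N2}
N'+\frac12\int\Gamma\lesssim\int E+\cI_\e+\cP .
\end{equation}

\noindent\textbf{Step 3:} Let $f=\mu^{\beta/2}\sigma^{m/2}\int_0^s(t^{m-1}g''(t))^{1/2}\ud t$. Then
\[
|\nabla f|^2\lesssim\Gamma+\mu^{-\beta}f^2,\qquad f^2\gtrsim\mu^\beta\rho^ms^{-\beta}\xi^{n+2}\gtrsim\mu^{2\beta}\rho^m\xi^{n+2}.
\]
By \eqref{eq:hardy}, $\int\mu^{-2\gamma}f^2\lesssim\int|\nabla f|^2$. For $\mu_1$ small the term $\mu^{-\beta}f^2$ can be absorbed, and so
\[
\int\mu^{-\gamma}\rho^m\xi^{n+2}\lesssim\int\Gamma .
\]
On the other hand, distinguishing whether $\xi\ge\mu^\beta$ or not, we find
\[
E\le\mu^{-3\beta}\rho^m\xi^{n+2}+C\mu^6\mathbf 1_{\{s>1\}}.
\]
Since $3\beta<\gamma$, the first term on the right is absorbed in \eqref{eq:N2} for $\mu_1$ small. The second is controlled by \eqref{eq:rem}. Finally, $\int\mu^{-\gamma}\rho^m\xi^{n+2}\gtrsim\mu_1^{-\gamma}\cP$, so the term $\cP$ in \eqref{eq:N2} is absorbed as well. We conclude that, for some $c>0$,
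\[
N'+c\,\mu_1^{-\gamma}\cP\lesssim\cD+\cI_\e .
\]
It remains to integrate in time, use \eqref{eq:diss}, let $\tau\to0$ by monotone convergence, and choose $\mu_1$ small in terms of $\lambda$.
\end{proof}

\section{Asymptotic Behavior of the Solutions}

We now construct the modified second moment and prove the main theorem. The test functions are obtained by flattening $|x|^2/2$ on disjoint balls of two kinds.

We first define the \textit{small profile}. Let $a=r_0/15$. Choose $Q\in C^1([0,\infty))$ such that $Q=0$ on $[0,a]$, $Q(r)=(r-a)^n$ in a right neighborhood of $a$, $Q'>0$ on $(a,\infty)$, and $Q(r)=r$ for $r\ge5a$. We also require that $Q(r)-r$ changes sign exactly once in $(0,5a)$ and has zero integral. Then $\psi_0(r)=\int_0^r(Q(t)-t)\ud t$ is negative on $(0,5a)$ and vanishes for $r\ge5a$.

Let $0\le\vartheta\le1$ be a smooth function equal to $1$ on $[0,3a]$ and to $0$ on $[4a,\infty)$, and set $\psi(x)=\psi_0(|x|)+c_0\vartheta(|x|)$. For $c_0>0$ small we have:
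\begin{itemize}
\item[(a)] $\psi=0$ outside $B_{5a}$, $\psi\le c_0$ everywhere, and $\psi=c_0-|x|^2/2$ in $B_a$;
\item[(b)] $\psi\le0$ outside $B_{a/4}$, and $\psi\le-c_1$ in $B_{3a}\setminus B_{a/4}$, with $c_1>0$ independent of $c_0$;
\item[(c)] $\delta^n\Id\lesssim\Id+D^2\psi\lesssim\delta^{n-1}\Id$, where $\delta=\min\{(|x|-a)_+,a\}$.
\end{itemize}
Suppose that $\int\psi(x-z)\rho\ge0$, and write $m_z=\rho(B_{a/4}(z))$. By (a) and (b), the mass in $B_{3a}(z)\setminus B_{a/4}(z)$ is at most $c_0m_z/c_1$. The mass in $B_{a/4}(z)$ exerts on the shell $S_z=\{a/2<|x-z|<2a\}$ a force whose inward component is at least a fixed multiple of $m_z$. We can therefore fix $c_0$ so small that, for some $c_2>0$ and with $\p_r$ the radial derivative about $z$,
\begin{equation}\label{eq:core}
\int\psi(x-z)\rho\ge0\quad\Longrightarrow\quad\rho(B_{3a}(z))\le2m_z\ \text{ and }\ \p_r\big(W*(\rho\mathbf 1_{B_{3a}(z)})\big)\ge c_2m_z\ \text{ in }S_z .
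\end{equation}

Next we define the \textit{large profiles}. Fix $\e>0$, and let $(b_i,z_i)$, $i=1,\dots,\ell$, be the tracks of mass larger than $\e$, with possibly $\ell=0$. Let $R_i$ be the radius of $b_i$, and let $h_i$ be given by Theorem~\ref{thm:shell}. Choose $Q_i\in C^1$ such that $Q_i=0$ on $[0,R_i+3h_i]$, $Q_i'>0$ afterwards, and $Q_i(r)=r$ for $r\ge R_i+5h_i$. Set $\psi_i(x)=\int_{|x|}^\infty(t-Q_i(t))\ud t$. Then $\Id+D^2\psi_i$ vanishes for $|x|\le R_i+3h_i$ and is positive definite elsewhere.

Constants which depend on $\e$ and on these tracks are denoted by $c_\e,C_\e$. The implicit constants in $\lesssim$ do not depend on them. For large $t$ we have
\begin{equation}\label{eq:light}
\mu(t,x)\le2\e\qquad\text{if }|x-z_i(t)|\ge R_i+L/3\text{ for all }i.
\end{equation}
Otherwise, some limit state along such points would contain a bump of mass larger than $\e$ meeting $B_{2r_0}$. By Proposition~\ref{prop:track} it would be one of the $b_i$, which is impossible since $2r_0<L/3$.

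We say that a function $\vf$ is \textit{admissible at time} $t$ if
\[
\vf(x)=\frac{|x|^2}2+\sum_{i=1}^\ell\psi_i(x-y_i)+\sum_{z\in\cZ}\psi(x-z),
\]
where $|y_i-z_i(t)|\le h_i/10$, the set $\cZ\subset\R^d$ is at most countable, and the open balls $B_{R_i+5h_i}(y_i)$ and $B_{5a}(z)$ are pairwise disjoint. Admissible functions exist for large $t$, since distinct tracks are separated. They are convex, and $|\vf-|x|^2/2|+|D^2\vf|\le C_\e$. We define
\[
\Phi(t)=\max\Big\{\int\vf\,\rho(t):\ \vf\text{ admissible at time }t\Big\}.
\]
The maximum is attained, because the admissible class is compact for local uniform convergence. Given a maximizer $\vf$, we set
\begin{equation}\label{eq:j}
j(x)=\int|\nabla W(x-y)|\Big(\int_{[x,y]}\p_e^2\vf\Big)\rho(y)\ud y\ \ge0,\qquad\cJ=\frac12\int\rho j ,
\end{equation}
where $e$ is the direction of the segment $[x,y]$. Thus $\cJ$ is the double integral, with its factor $\frac12$, in \eqref{eq:weak}. At each time we pick a maximizer for which $\cJ$ is smallest, so that $\cJ$ is lower semicontinuous in $t$.

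\begin{lemma}\label{lem:env}
For all maximizers, $y_i-z_i(t)\to0$ as $t\to\infty$. For large $t$ the function $\Phi$ is locally Lipschitz, and
\[
\Phi'\le\int\rho^m\Delta\vf-\cJ\qquad\text{a.e.}
\]
\end{lemma}

\begin{proof}
By the definition of a track, for admissible $y_i$ we have
\[
\int\psi_i(x-y_i)\rho=\int\psi_ib_i-\frac12|y_i-z_i(t)|^2\int b_i+o(1).
\]
The small balls meeting $B_{R_i+5h_i}(z_i(t))$ lie in $\{R_i<|x-z_i(t)|<R_i+L/2\}$, where $\rho\to0$ uniformly. Deleting them and moving $y_i$ to $z_i(t)$ thus gains $\frac12|y_i-z_i(t)|^2\int b_i-o(1)$. This proves the first claim.

Consequently, for large $t$, a maximizer $\vf$ at time $t$ is admissible at all times $t'$ in a fixed neighborhood of $t$. Hence $\Phi(t)-\Phi(t')\le\int\vf\,(\rho(t)-\rho(t'))$. The right-hand side of \eqref{eq:weak} is bounded by $C_\e$, so $\Phi$ is locally Lipschitz. Dividing by $t-t'$ and letting $t'\uparrow t$ gives the inequality.
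\end{proof}

The next proposition shows that the pressure seen by a maximizer is dominated by the attraction.

\begin{prop}\label{prop:key}
If $\e$ is small enough, there is $\e'>0$ such that for a.e.\ large $t$
\[
\int\rho^m\Delta\vf\le\frac12\cJ+C(\cD+\cP)\qquad\text{and}\qquad\cI_{\e'}\le C_\e\cJ .
\]
\end{prop}

\begin{proof}
We have $\Delta\vf=0$ in the balls $B_{R_i+3h_i}(y_i)$. We split the rest of the space into
\[
X=\bigcup_i\{R_i+3h_i\le|x-y_i|<R_i+L/2\},\qquad Y=\bigcap_i\{|x-y_i|\ge R_i+L/2\}.
\]

\noindent\textbf{Step 1:} We start with $X$. By Theorem~\ref{thm:shell}, the mass of the part of $X$ where $|x-y_i|<R_i+4h_i$ is at most $C_\e\cD$. At the remaining points of $X$ we have $j\ge c_\e$. Indeed, such a point $x$ is within distance $3L/4$ of a fixed amount of the mass in $B_{R_i}(y_i)$, and the segments joining $x$ to this mass cross the shell $\{R_i+\frac72h_i<|\cdot-y_i|<R_i+4h_i\}$, where $D^2\vf\ge c_\e\Id$. Since $\sup_X\rho\to0$, it follows that
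\begin{equation}\label{eq:X}
\int_X\rho^m\Delta\vf\le o(1)\,(\cD+\cJ)\qquad\text{as }t\to\infty.
\end{equation}

\noindent\textbf{Step 2:} Let $\delta(x)$ be the minimum of $a$ and the distance of $x$ from $\bigcup_{z\in\cZ}B_a(z)$. By (c), $\Delta\vf\lesssim\delta^{n-1}$ in $Y$. We claim that
\begin{equation}\label{eq:jlow}
j\gtrsim\delta^{n+1}\mu\qquad\text{in }Y.
\end{equation}
Let $x\in Y$ with $\delta(x)>0$, and set $a_0=\min\{a/2,\sqrt{c_0}\}$. We build a competitor by deleting the small balls which meet $B_{5a}(x)$ and adding the point $x$ to $\cZ$. The result is admissible.

The deleted balls lie in $B_{r_0}(x)$, and the sets $B_{a/4}(z)$ do not meet $B_{a_0}(x)$. By (a) and (b), the deleted balls contribute at most $c_0\,\rho(B_{r_0}(x)\setminus B_{a_0}(x))$. The new ball contributes at least
\[
\frac{c_0}2\rho(B_{a_0}(x))-\|\psi\|_{L^\infty}\,\rho(B_{r_0}(x)\setminus B_{a_0}(x)).
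\]
Maximality therefore gives $\rho(B_{a_0}(x))\lesssim\rho(B_{r_0}(x)\setminus B_{a_0}(x))$, and so
\[
\mu(x)\lesssim\rho(B_{2r_0}(x)\setminus B_{a_0}(x)).
\]
For $y$ in this annulus we have $|\nabla W(x-y)|\gtrsim1$. By (c), $D^2\vf\gtrsim\delta(x)^n\Id$ on an initial part of $[x,y]$ of length $\min\{\delta(x)/2,a_0\}\gtrsim\delta(x)$. This proves \eqref{eq:jlow}.

By \eqref{eq:light}, $\mu\le2\e$ in $Y$ and in all the small balls meeting $Y$. Where $\delta\ge\mu^{\beta/4}$, \eqref{eq:jlow} gives $\mu^{1+\beta}\delta^{n-1}\lesssim\e^{\beta/2}j$. Where $0<\delta<\mu^{\beta/4}$ we have $\mu^{1+\beta}\delta^{n-1}\le\mu^4$, and for small $\e$ these points lie in the shells $S_z'=\{a<|x-z|<2a\}$, $z\in\cZ$. Recalling \eqref{eq:lowp}, we obtain
\begin{equation}\label{eq:Y}
\int_Y\rho^m\Delta\vf\lesssim\cP+\e^{\beta/2}\cJ+\sum_z\int_{S'_z}\rho\,\mu^4,
\end{equation}
where the sum runs over the $z\in\cZ$ whose small ball meets $Y$.

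\noindent\textbf{Step 3:} Fix such a $z$. Deleting its ball does not increase $\int\vf\rho$, so \eqref{eq:core} applies. We may assume that $m_z>0$, since otherwise $S_z$ carries no mass. For $x\in S_z$ set
\[
f(x)=\int_{\{|y-z|\ge3a\}}|\nabla W(x-y)|\rho(y)\ud y\lesssim1 .
\]
The segments joining $x$ to these points $y$ cross $\{2a<|\cdot-z|<3a\}$, where $D^2\vf\gtrsim\Id$. Together with \eqref{eq:core}, this gives
\begin{equation}\label{eq:f}
f\lesssim j,\qquad m_z\le\mu\lesssim m_z+f\qquad\text{in }S_z .
\end{equation}
In particular $m_z\le2\e$ and $\mu^4\lesssim m_z^4+\e^3j$ in $S_z$.

By \eqref{eq:core} we also have $\p_r\rho^m\le-c_2m_z\rho+\rho(|v|+f)$ in $S_z$. Lemma~\ref{lem:ray} with $R=h=a/2$ yields, for some $c>0$,
\[
m_z^4\,\rho(S_z')\lesssim m_z^2\int_{S_z}\rho\,(|v|^2+f^2)+m_z^3\int_{S_z\cap\{\rho^{m-1}\ge c\,m_z\}}\rho^m .
\]
Consider a point of the last domain of integration at which \eqref{eq:lowp} holds. There $m_z\lesssim\e^\beta\mu$, so for small $\e$ \eqref{eq:f} gives $\mu\lesssim f$, and hence $\rho^m\lesssim\rho j$. The other points are accounted for by $\cP$. Since the shells $S_z$ are disjoint, we conclude that
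\[
\sum_z\int_{S'_z}\rho\,\mu^4\lesssim\e^2(\cD+\cJ+\cP).
\]
Combined with \eqref{eq:X} and \eqref{eq:Y}, this proves the first inequality for $\e$ small and $t$ large.

\noindent\textbf{Step 4:} Since $6h_i<r_0/2$, there is $\e'>0$ such that $\mu>\e'$ in each $B_{R_i+6h_i}(y_i)$ for large $t$. Let $\mu(x)\le\e'$ and $|x-y|\ge r_0$. If $|x-z|\le2a$ for some $z\in\cZ$, then $[x,y]$ crosses $\{2a<|\cdot-z|<3a\}$. Otherwise $D^2\vf\gtrsim\Id$ in a ball of radius $c_\e$ around $x$. In both cases $\int_{[x,y]}\p_e^2\vf\ge c_\e$. Hence $j\ge c_\e\iota$ on $\{\mu\le\e'\}$, which gives the second inequality.
\end{proof}

\begin{proof}[\textbf{Proof of the main theorem}]
\noindent\textbf{Step 1:} Fix any $\e$ for which Proposition~\ref{prop:key} holds. By Lemma~\ref{lem:env},
\[
\Phi'+\tfrac12\cJ\le C(\cD+\cP)\qquad\text{for a.e.\ large }t.
\]
We apply Proposition~\ref{prop:pressure} with $\e'$ in place of $\e$, and with $\lambda$ so small that $CC_\e\lambda\le1/4$. For $t_0$ large and all $t\ge t_0$, using \eqref{eq:diss}, we get
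\[
\Phi(t)+\frac14\int_{t_0}^t\cJ\le\Phi(t_0)+C\cE(\rho_0)+C\lambda .
\]
Since $\Phi\ge\frac12\int|x|^2\rho-C_\e$, and the second moment is bounded on $[0,t_0]$ by \eqref{eq:weak}, it follows that
\begin{equation}\label{eq:final}
\sup_{t\ge0}\int|x|^2\rho(t)<\infty,\qquad\int_{t_0}^\infty\cJ\ud t<\infty .
\end{equation}

\noindent\textbf{Step 2:} We show that $z(t)$ converges for every track $(b,z)$. Choosing $\e<\int b$ in Step 1, we may assume that it is one of the tracks $(b_i,z_i)$, and we drop the index. By \eqref{eq:final}, the curve $z$ is bounded.

Let $\zeta$ be the cutoff from the proof of Proposition~\ref{prop:track}, now centered at $z(t)$, and let $S'=\{R+2h<|x-z(t)|<R+4h\}$. For large $t$, Theorem~\ref{thm:shell} gives $\rho(S')\le C_\e\cD$. The vector $Z(t)=\int x\,\zeta\rho$ satisfies
\[
Z'=\int x\,\rho\,\nabla\zeta\cdot(v-z')+\int\rho^m\nabla\zeta-\iint\zeta(x)(1-\zeta(y))\nabla W(x-y)\,\rho(x)\rho(y),
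\]
where we used that $\nabla W$ is odd. The first two terms are bounded by $C_\e(\rho(S')+\cD)$, and so is the part of the third in which $x$ or $y$ lies in $S'$.

In the remaining part, $|x-z(t)|\le R+2h$ and $|y-z(t)|\ge R+4h$. The segment $[x,y]$ then crosses a shell of width $h/2$ on which $D^2\vf\ge c_\e\Id$. By \eqref{eq:j}, this part is at most $C_\e\cJ$. Hence $|Z'|\le C_\e(\cD+\cJ)$, which is integrable by \eqref{eq:diss} and \eqref{eq:final}. Since $Z(t)=z(t)\int b+o(1)$, the curve $z$ converges.

\noindent\textbf{Step 3:} Let $(b_j,z_j)$ be the family of all tracks, which is at most countable, and let $y_j=\lim_{t\to\infty}z_j(t)$. Let $u$ be a limit state along $(t_k,0)$, for any $t_k\to\infty$. By the definition of a track, every $b_j(\cdot-y_j)$ is a bump of $u$. Conversely, by Proposition~\ref{prop:track}, every bump of $u$ is of this form. Therefore
\[
u=\sum_jb_j(\cdot-y_j),
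\]
independently of the sequence $t_k$, and $\rho(t)\to u$ locally uniformly. By \eqref{eq:final} the convergence also holds in $L^1$, so $\int u=M$. By uniform continuity it then holds in $L^\infty$. The separation of the supports is part of Proposition~\ref{prop:stat}.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AGS} L. Ambrosio, N. Gigli and G. Savar\'e, \emph{Gradient flows in metric spaces and in the space of probability measures}, 2nd ed., Birkh\"auser, 2008.

\bibitem{AB} R. Anguelov and C. Bright, \emph{Stationary states of aggregation-diffusion equations with compactly supported attraction kernels: radial symmetry and mass-independent boundedness}, arXiv:2408.11921.

\bibitem{APS} N. J. Armstrong, K. J. Painter and J. A. Sherratt, \emph{A continuum approach to modelling cell--cell adhesion}, J. Theoret. Biol. 243 (2006).

\bibitem{BRB} J. Bedrossian, N. Rodr\'iguez and A. L. Bertozzi, \emph{Local and global well-posedness for aggregation equations and Patlak--Keller--Segel models with degenerate diffusion}, Nonlinearity 24 (2011).

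\bibitem{BHT} V. D. Blondel, J. M. Hendrickx and J. N. Tsitsiklis, \emph{Continuous-time average-preserving opinion dynamics with opinion-dependent communications}, SIAM J. Control Optim. 48 (2010).

\bibitem{BDF} M. Burger, M. Di Francesco and M. Franek, \emph{Stationary states of quadratic diffusion equations with long-range attraction}, Commun. Math. Sci. 11 (2013).

\bibitem{BFH} M. Burger, R. Fetecau and Y. Huang, \emph{Stationary states and asymptotic behavior of aggregation models with nonlinear local repulsion}, SIAM J. Appl. Dyn. Syst. 13 (2014).

\bibitem{CFT} C. Canuto, F. Fagnani and P. Tilli, \emph{An Eulerian approach to the analysis of Krause's consensus models}, SIAM J. Control Optim. 50 (2012).

\bibitem{CCY} J. A. Carrillo, K. Craig and Y. Yao, \emph{Aggregation-diffusion equations: dynamics, asymptotics, and singular limits}, in Active Particles, Vol.~2, Birkh\"auser, 2019.

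\bibitem{CHVY} J. A. Carrillo, S. Hittmeir, B. Volzone and Y. Yao, \emph{Nonlinear aggregation-diffusion equations: radial symmetry and long time asymptotics}, Invent. Math. 218 (2019).

\bibitem{DYY} M. G. Delgadino, X. Yan and Y. Yao, \emph{Uniqueness and non-uniqueness of steady states of aggregation-diffusion equations}, Comm. Pure Appl. Math. 75 (2022). Numbering as in arXiv:1908.09782.

\bibitem{Deng1} Y. Deng, \emph{Quantitative stability of aggregation-diffusion under local attraction}, arXiv:2610.07264.

\bibitem{Deng2} Y. Deng, \emph{Sharp quantitative convergence of compactly supported aggregation-diffusion}, arXiv:2610.29000.

\bibitem{DiB} E. DiBenedetto, \emph{Continuity of weak solutions to a general porous medium equation}, Indiana Univ. Math. J. 32 (1983).

\bibitem{GT} D. Gilbarg and N. S. Trudinger, \emph{Elliptic partial differential equations of second order}, Springer, 2001.

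\bibitem{KZ} I. Kim and Y. P. Zhang, \emph{Regularity properties of degenerate diffusion equations with drifts}, SIAM J. Math. Anal. 50 (2018).

\bibitem{Shu} R. Shu, \emph{Equilibration of aggregation-diffusion equations with weak interaction forces}, SIAM J. Math. Anal. 53 (2021).

\bibitem{TBL} C. M. Topaz, A. L. Bertozzi and M. A. Lewis, \emph{A nonlocal continuum model for biological aggregation}, Bull. Math. Biol. 68 (2006).

\end{thebibliography}

\end{document}
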